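# Lozenge tilings with inhomogeneous weights and the regularity of limit shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the variational problem for the limit shape of random lozenge tilings with slowly varying weights. Its Euler–Lagrange equation has an inhomogeneous term $w$, and Duits, Duse and Liu posed the regularity of the minimizer as an open problem. We develop this regularity theory for every smooth $w$ and arbitrary boundary values. The minimizer is $C^1$ between the obstacles, and its gradient degenerates at the whole frozen boundary. That boundary is a smooth curve with only cusps and tacnodes, except where it contains a characteristic that leaves the domain or has conjugate points. Both exceptions occur. For polygons and arbitrary analytic $w$, the frozen boundary is a finite union of analytic arcs, and the Pokrovsky–Talapov law holds on the non-characteristic arcs. No integrability is assumed. The main step realizes the liquid region as one half of a pseudoholomorphic curve in the complexified space of characteristics.

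## 1. Introduction

The height function of a large random tiling concentrates around a deterministic surface, and the study of finer asymptotics starts from the geometry of that surface. Edge statistics depend on how the frozen boundary curves and where it is singular. Global fluctuations are described by a complex structure on the liquid region. See [AH, Hu] for uniform lozenge tilings of polygons. The purpose of this paper is to determine this geometry when the weights vary in space.

### Lozenge tilings with slowly varying weights

Tile a large domain by lozenges, and give each lozenge a positive weight depending smoothly on its rescaled position. By the variational principle [CKP, MPT], the limiting height function minimizes

$$\int\big(\sigma(\nabla h)+wh\big)\,dx\,dy,\qquad \sigma(p)=\frac1\pi\sum_{j=1}^3\int_0^{p_j}\log(2\sin\pi t)\,dt,\qquad p_3=1-p_1-p_2. \tag{1.1}$$

The boundary values are prescribed, and $\nabla h$ must lie in the triangle $N=\{p_1,p_2,p_3\ge0\}$. The function $w$ is a combination of logarithmic derivatives of the weights. It vanishes for the uniform measure and is constant for the measure $q^{\mathrm{volume}}$. For the $q$-Racah weights of [BGR] it is an explicit non-constant function.

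### Regularity of the limit shape

The functional is not differentiable, and its ellipticity degenerates on $\partial N$. For $w=0$, De Silva and Savin [DS] proved that the minimizer is $C^1$ between the obstacles, and that $\nabla h\to\partial N$ at the boundary of the liquid region. Astala, Duse, Prause and Zhong [ADPZ] then classified the frozen boundaries. For polygons these are algebraic, their only singularities are cusps and tacnodes, and $h$ leaves a facet with the Pokrovsky–Talapov exponent $3/2$.

For $w\ne0$, the descriptions that we know of rest on exact solutions. These cover constant $w$ on a class of polygons [KO], and $q$-Racah weights on hexagons and trapezoids [BGR, DK, GH, DDL]. A related free boundary problem has been studied in one-dimensional mean field games; see [Mu] and its references.

Duits, Duse and Liu [DDL, Section 5] raised the general problem. They asked for an extension of the theorem of De Silva and Savin, and for the regularity of the frozen boundary. They also explained why the factorization behind [ADPZ] breaks down, and noted that local convexity of the frozen boundary is lost.

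We answer both questions for smooth $w$. The answer to the second is phrased in terms of the equation

$$y''=\pi w(x,y)\,y'(1-y'), \tag{1.2}$$

whose solutions we call *characteristics*. They take over the role that straight lines play for $w=0$. The frozen boundary is an envelope of characteristics, and the liquid region is strictly convex relative to them. There is also a new effect: the frozen boundary can follow a characteristic between two conjugate points.

We do not treat singular weights, for which corners appear in [DDL], or fluctuations. Near the new arcs we describe the boundary only for analytic $w$.

### Characteristics and holomorphic curves

For integrable weights, first integrals of the complex Burgers equation are holomorphic on the liquid region [KO, BGR, GH]. Locally, first integrals always exist: one can take the initial position and slope in (1.2). They map the liquid region to a curve in $\mathbb C^2$ whose boundary lies in $\mathbb R^2$. We show that this curve and its mirror image form one pseudoholomorphic curve, without knowing anything about the boundary in advance. The classification then comes from a Taylor expansion.

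The four-dimensional space that we use is the twistor space of a projective structure, and the map to $\mathbb C^2$ is a local form of the blow-down of LeBrun and Mason [LM]. Reflection of analytic curves across $\mathbb R^n$ goes back to Alexander [Al], and our area estimate follows ideas of Chirka and Sibony [Ch, Si]. In the proofs of interior regularity we count sign changes around saddle points, as in [DS] and in the work of Finn and Osserman on minimal graphs [FO].

### Overview of the paper

Section 2 states the main results, and Section 3 shows by example that the exceptions in them are necessary. Section 4 proves the interior regularity of the minimizer. Section 5 treats the frozen boundary, and Section 6 applies the results to polygons. A family of comparison solutions is constructed in Appendix A.

## 2. Limit shapes and frozen boundaries for inhomogeneous weights

### 2.1. Variational problem

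The *lattice directions* are $\nu_1=(-1,0)$, $\nu_2=(0,-1)$ and $\nu_3=(1,1)$. With $(c_1,c_2,c_3)=(0,0,1)$ we have $N=\{p: p\cdot\nu_j\le c_j\}$. A function is *admissible* if it is locally Lipschitz with gradient in $N$ almost everywhere. It is *saturated* on a segment parallel to $\nu_j$ if its derivative along $\nu_j$ equals $c_j$ there.

Throughout, $D\subset\mathbb R^2$ is open, $w\in C^\infty(D)$, and $h$ is a *minimizer in $D$*. This means that $h$ is admissible, and that no admissible modification on a compact subset of $D$ decreases (1.1). Limit shapes for arbitrary boundary values are examples.

The class of such problems has two symmetries that we will use. One is $h(z)\mapsto-h(-z)$. The other permutes the $\nu_j$ cyclically by a linear map and adds a linear function to $h$, which permutes $p_1,p_2,p_3$.

### 2.2. The liquid region

Let $\mathcal L$ be the set of points where $h$ is differentiable with gradient in the interior $N^\circ$.

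**Theorem 2.1.**

*(a) The set $\mathcal L$ is open. On it, $h$ is smooth and $\operatorname{div}\nabla\sigma(\nabla h)=w$.*

*(b) If $z_k\in\mathcal L$ converge to a point of $D\setminus\mathcal L$, then $\operatorname{dist}(\nabla h(z_k),\partial N)\to0$.*

*(c) If $W\subset D\setminus\mathcal L$ is open, then no admissible function other than $h$ agrees with $h$ outside a compact subset of $W$.*

Call $z\in D$ *pinned* if $h$ is saturated on one of the six lattice half-lines from $z$, for as long as that half-line stays in $D$. The points that are not pinned form an open set.

**Theorem 2.2.** *The minimizer is $C^1$ on the set of points that are not pinned.*

In a boundary value problem, the *obstacles* are the smallest and largest admissible functions with the given boundary values. At a pinned point $h$ equals one of them. So $h$ is $C^1$ between the obstacles, which is the extension of [DS, Theorem 1.3] asked for in [DDL].

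### 2.3. The frozen boundary

On $\mathcal L$ define the complex slope

$$f=\frac{\sin\pi h_x}{\sin\pi h_y}\,e^{i\pi(1-h_x-h_y)}.$$

In the notation of [DDL] this is $1-1/\Omega$. The map $\nabla h\mapsto f$ is a diffeomorphism from $N^\circ$ to the upper half-plane $\mathbb H$, and

$$\log\frac f{1-f}=\pi\sigma_1(\nabla h)+i\pi(1-h_y),\qquad-\log(1-f)=\pi\sigma_2(\nabla h)+i\pi h_x. \tag{2.1}$$

Hence the Euler–Lagrange equation and the identity $h_{xy}=h_{yx}$ are together equivalent to

$$f_x+ff_y=\pi w\,f(1-f). \tag{2.2}$$

The characteristics are the graphs of solutions of (1.2), together with the vertical lines. Under the cyclic symmetry $f$ transforms like a slope $dy/dx$, and characteristics go to characteristics. Lines of slope $0,1,\infty$ are characteristics. We may therefore always assume that a given characteristic has slope in $[0,1]$ along its whole length.

Two distinct points of a characteristic are *conjugate* if a non-zero solution of the linearized equation

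$$j''=\pi w(1-2y')\,j'+\pi w_y\,y'(1-y')\,j \tag{2.3}$$

vanishes at both. For $z_0\in\partial\mathcal L$ we use the following terms.

- *Fold.* Near $z_0$, the set $\mathcal L$ is one side of a smooth arc. The characteristic tangent to the arc at $z_0$ separates from it quadratically, on the other side.
- *Cusp.* In suitable smooth coordinates near $z_0$, the boundary is a smooth parametrized curve $(\alpha^2+O(\alpha^3),\alpha^3+O(\alpha^4))$, and $\mathcal L$ is its wide side.
- *Tacnode.* Near $z_0$, the set $\mathcal L$ is the disjoint union of two regions with a fold at $z_0$, on opposite sides of the same characteristic.

A *ray* is a characteristic arc in $\partial\mathcal L$ that leaves every compact subset of $D$. A *bridge* is a compact characteristic arc in $\partial\mathcal L$ that contains two conjugate points.

**Theorem 2.3.** *Every point of $\partial\mathcal L\cap D$ is a fold, a cusp or a tacnode, or lies on a ray or a bridge. If $w$ is real analytic, then near every point that is not on a ray, $\partial\mathcal L$ is a finite union of analytic arcs.*

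Here an analytic arc is the image of a compact interval under a real analytic map.

**Theorem 2.4.** *Near a fold $z_0$, let $d$ be the distance to $\partial\mathcal L$. Then $f=A+i\sqrt d\,B$ in $\mathcal L$, where $A$ and $B>0$ are real and smooth across the boundary. If the tangent at $z_0$ is not a lattice direction, then*

$$h=\ell+d^{3/2}\,\Phi\quad\text{in }\mathcal L\text{ near }z_0.$$

*Here $\ell$ is affine with gradient a vertex of $N$, and $\Phi$ is smooth and non-zero. If $w$ is analytic, so are $A$, $B$ and $\Phi$.*

### 2.4. Polygons

A *lattice polygon* is a bounded domain $P$ whose boundary consists of finitely many disjoint simple closed polygonal curves with sides in lattice directions. Boundary values are *natural* if they have an admissible extension and are saturated on every side. The hexagon is the basic example.

**Theorem 2.5.** *Let $h$ minimize (1.1) on a lattice polygon $P$ with natural boundary values, where $w$ is smooth near $\overline P$. Then Theorems 2.1(b), 2.3 and 2.4 hold at all points of $\partial\mathcal L$, including those on $\partial P$, and there are no rays.*

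*(a) If $w$ is analytic, then $\partial\mathcal L$ is a finite union of analytic arcs. Apart from finitely many bridges, cusps and tacnodes, it consists of folds.*

*(b) If no characteristic arc in $\overline P$ has conjugate points, then $\partial\mathcal L$ consists of folds and finitely many cusps and tacnodes.*

*In both cases $\mathcal L$ has finitely many components, and each is finitely connected.*

Part (a) covers the non-singular $q$-Racah weights on every lattice polygon. By (2.3), part (b) applies when $w$ is constant, and when $\|w\|_{C^1}$ is small in terms of the diameter of $P$.

## 3. Two examples: a ray and a bridge

Suppose $f$ is continuous on a convex domain and equals $\frac12$ on a line or segment $K$. Suppose that off $K$ it takes values in $\mathbb H$ and solves (2.2). Then (2.1) defines continuous vector fields $\nabla h$ and $\nabla\sigma(\nabla h)$. The first is curl free and the second has divergence $w$, off $K$ and hence weakly across $K$. By convexity, $h$ is a minimizer, and $\partial\mathcal L=K$. Put $s=y-x/2$.

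### 3.1. A ray

For $w=0$ take $f=\frac12+\frac{sx+i|s|}{1+x^2}$. The frozen boundary is the line $s=0$. The minimizer separates from an affine function quadratically there, so the exponent $3/2$ fails.

### 3.2. A bridge

Take $w=-4s/\pi$, so that (1.2) reads $s''=-s(1-4s'^2)$. The endpoints of $K=\{0\le x\le\pi,\ s=0\}$ are conjugate. Let $S(x,\xi)$ be the complex solution with $S(0)=-i\xi^2$ and $S'(0)=\xi$. Then

$$S=\xi\sin x-i\xi^2\cos x+O(\xi^3),\qquad S'=\xi\cos x+i\xi^2\sin x+O(\xi^3).$$

For real $(x,s)$ near $K$, we count the roots of $S(x,\xi)=s$ in a small fixed disc that have $\operatorname{Im}S'>0$. If $S'$ is real at a root, then the initial data are real, so $\xi=0$ and $s=0$.

For $s=0$, a non-zero root exists only near the ends of $K$, and it has $S'=-i\sin x+O(\sin^2x)$. It is therefore counted off $K$ and not on $K$. In particular, near $K$ no counted root reaches the boundary of the disc. So the count is constant on each side of $s=0$, and setting $x=\pi/2$ shows that it equals one.

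Thus there is exactly one such root at each point near $K$ but not on it, and this root tends to $0$ on $K$. By the method of characteristics, $f=\frac12+S'$ solves (2.2). We obtain a minimizer whose frozen boundary is an isolated slit inside the liquid region.

## 4. Proof of the interior regularity theorems

### 4.1. Preliminaries

We use two published results.

**Theorem A** (Savin [Sa, Theorem 1.1]). *Let $F(M,q,z)$ be non-decreasing in the symmetric matrix $M$, with $F(0,0,z)=0$. Suppose it is uniformly elliptic and $C^2$ for $|M|,|q|\le\delta$ and $z\in B_1$. Then every viscosity solution of $F(D^2g,\nabla g,z)=0$ in $B_1$ with $|g|\le\varepsilon$ satisfies $\|g\|_{C^{2,1/2}(B_{1/2})}\le\delta$. Here $\varepsilon>0$ depends only on $\delta$, the ellipticity constants and the $C^2$ bound.*

**Theorem B** (De Silva and Savin [DS, Theorem 4.1]). *Theorem 2.1(b) holds when $w=0$.*

Write $Q\psi=\operatorname{div}\nabla\sigma(\nabla\psi)-w$. A *classical solution* is a smooth $\psi$ with $\nabla\psi\in N^\circ$ and $Q\psi=0$. For each $z_0\in D$ and $p\in N^\circ$ there is one near $z_0$ with $\nabla\psi(z_0)=p$. Indeed, rescaling a disc of radius $r$ to unit size multiplies $w$ by $r$, and the implicit function theorem in Hölder spaces applies at the function $p\cdot z$.

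**Lemma 4.1.** *Let $W\subset D$ be open, and let $\psi\in C^2(W)$ have gradient in a compact set $K\subset N^\circ$. Let $E\Subset W$ be a union of components of $\{h\ne\psi\}$, and put $\phi=(h-\psi)1_E$. Then, with $c_K>0$,*

$$c_K\int|\nabla\phi|^2\le\int\phi\,Q\psi .$$

*Proof.* Since $\sigma$ is convex with positive Hessian near $K$, we have
$$\sigma(q)-\sigma(p)\ge\nabla\sigma(p)\cdot(q-p)+c_K|q-p|^2,\qquad p\in K,\ q\in N.$$
The function $h-\phi$ is an admissible competitor. Hence
$$0\ge\int_E\big(\sigma(\nabla h)-\sigma(\nabla\psi)+w\phi\big)\ge\int\big(\nabla\sigma(\nabla\psi)\cdot\nabla\phi+w\phi+c_K|\nabla\phi|^2\big).$$
Now integrate by parts. ∎

**Corollary 4.2.**

*(a) If $\psi$ is a classical solution in $W$ and $a\in\mathbb R$, then no component of $\{h-\psi\ne a\}$ is relatively compact in $W$.*

*(b) Let $\psi$ be $C^2$ with $\nabla\psi(z)\in N^\circ$. If $h-\psi$ has a local maximum at $z$, then $Q\psi(z)\ge0$. At a local minimum, $Q\psi(z)\le0$. In both cases there are $z_k\in\mathcal L$ with $z_k\to z$ and $\nabla h(z_k)\to\nabla\psi(z)$.*

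*Proof.* Part (a) is immediate. For (b), add a quartic term to make the extremum strict, and add a constant so that $\sup|\phi|=s$ is small. As $s\to0$, the set $E$ shrinks to $z$, and Lemma 4.1 gives the sign of $Q\psi(z)$. It also shows that the mean of $|\nabla h-\nabla\psi|^2$ over $E$ is $O(s)$. ∎

Given $z_k\to z_0\in D$ and $r_k\to0$, put $h_k(z)=(h(z_k+r_kz)-h(z_k))/r_k$. A subsequence converges locally uniformly, and we call its limit $h_\infty$ a *blow-up*.

**Lemma 4.3.** *A blow-up is a minimizer in $\mathbb R^2$ for $w=0$. Suppose it is differentiable at $z$ with gradient $p\in N^\circ$. Then on a disc about $z$, the $h_k$ are smooth for large $k$, have gradients in $N^\circ$, and converge in $C^2$.*

*Proof.* Let $v$ be admissible and equal to $h_\infty$ outside a compact subset of a disc $B$. Choose $\varepsilon_k\to0$ with $\varepsilon_k>\sup_B|h_k-h_\infty|$. Comparing $h_k$ with $\max(v-\varepsilon_k,\min(h_k,v+\varepsilon_k))$ gives
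$$\int_{B\cap\{|h_k-v|>\varepsilon_k\}}\big(\sigma(\nabla h_k)-\sigma(\nabla v)\big)\le o(1).$$
The indicators of these sets converge pointwise to that of $\{h_\infty\ne v\}$. Since $\sigma$ is bounded and convex, lower semicontinuity proves the first claim.

For the second, take a classical solution $\psi$ with $\nabla\psi(z_0)=p$. Its rescalings $\psi_k$ converge smoothly to a linear function. By Corollary 4.2(b), $h_k-\psi_k$ is a viscosity solution for
$$F(M,q,\cdot)=\chi(q)\Big(\sum_{i,j}\sigma_{ij}(\nabla\psi_k+q)(\partial_{ij}\psi_k+M_{ij})-r_kw(z_k+r_k\,\cdot)\Big).$$
Here $\chi\ge0$ is a cutoff with small support that equals $1$ near $0$. For any $\varepsilon>0$, the oscillation of $h_k-\psi_k$ on $B_\rho(z)$ is below $\varepsilon\rho$ if $\rho$ is small and $k$ is large. Apply Theorem A at scale $\rho$, and then Schauder estimates. ∎

Taking $z_k=z_0\in\mathcal L$ proves Theorem 2.1(a).

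**Lemma 4.4.** *If a blow-up agrees with an affine function of slope $p\in N^\circ$ on a set of positive measure, then it is that affine function.*

*Proof.* Almost every point of the set is liquid. Since $w=0$, the blow-up is analytic on its liquid region, and so it is affine on some component. By Theorem B, that component has no boundary. ∎

### 4.2. Proof of Theorem 2.1

We first prove (c). Suppose $v\neq h$ is admissible and $v-h$ has compact support in $W$. Mollify $v$, and take a convex combination with a linear function of slope in $N^\circ$. This gives a smooth $\psi$, close to $v$, with $\nabla\psi\in N^\circ$. Then $h-\psi$ has a local extremum in $W$, and Corollary 4.2(b) gives a liquid point in $W$.

Part (b) is not a direct consequence of Theorem B by compactness, because entire minimizers with liquid points need not be affine; see Section 3.1. We must show that small copies of such minimizers cannot accumulate.

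Suppose that $z_k\in\mathcal L$, $z_k\to z_0\in D\setminus\mathcal L$ and $\nabla h(z_k)\to p_0\in N^\circ$. Fix $\delta$ with $\overline{B_{\delta}(p_0)}\subset N^\circ$. Let $r_k$ be the radius of the largest disc about $z_k$ that lies in $\mathcal L$ and on which $|\nabla h-p_0|<\delta$. Then $0<r_k\le|z_k-z_0|$ for large $k$. We pass to subsequences freely. The following observation will be used twice.

$(*)$ *A blow-up with centres $s_k\in B_{r_k}(z_k)$ and radii $R_k\ge r_k$ is never linear with slope in $B_{\delta/2}(p_0)$.*

Otherwise Lemma 4.3 would show that $B_{3R_k}(s_k)$ is liquid with $|\nabla h-p_0|<\delta$. This disc contains $B_{2r_k}(z_k)$, contrary to the choice of $r_k$.

**STEP 1: saddle points accumulate at $z_0$.**

Let $h_\infty$ be a blow-up with centres $z_k$ and radii $r_k$. On $B_1$ the equations are uniformly elliptic, so the convergence is locally $C^2$ there and $\nabla h_\infty(0)=p_0$. By $(*)$ and Lemma 4.4, there is $z_*\in B_{1/2}$ with $D^2h_\infty(z_*)\ne0$ and $p:=\nabla h_\infty(z_*)\in B_{\delta/2}(p_0)$. The equation forces $\det D^2h_\infty(z_*)<0$.

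Let $\psi$ be a classical solution near $z_0$ with $\nabla\psi(z_0)=p$, and put $g=h-\psi$. By the $C^2$ convergence, $g$ has non-degenerate saddle points $s_k=z_k+r_k(z_*+o(1))$. They are liquid and tend to $z_0$, so we may assume that they are distinct. Put $a_k=g(s_k)$. For a fixed unit vector $e$ and some $c\in(0,1)$,

$$g(s_k+tr_ke)\ge a_k+ct^2r_k\qquad(|t|\le c). \tag{4.1}$$

**STEP 2: one of the adjacent superlevel sets is low.**

Fix a small $\rho>0$. Let $U_k^\pm$ be the components of $\{g>a_k\}\cap B_\rho(z_0)$ that contain $s_k\pm cr_ke$. We claim that
$$\min_\pm\ \sup_{U_k^\pm}\,(g-a_k)\to0 .$$

If not, there are $\varepsilon>0$ and convergent sequences $P_k^\pm\in U_k^\pm$ with $g(P_k^\pm)\ge a_k+\varepsilon$. Choose large $k\ne l$ with $a_k\le a_l$. Then $g>a_l$ on the segments $[P_k^\pm,P_l^\pm]$. Form the loop
$$s_k\to P_k^+\to P_l^+\to s_l\to P_l^-\to P_k^-\to s_k,$$
using these segments, the segments in (4.1), and paths in $U_k^\pm$ and $U_l^\pm$.

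On this loop $g\ge a_k$, and the loop passes through $s_k$ exactly once, along a straight segment. There are points with $g<a_k$ arbitrarily close to $s_k$ on both sides of that segment. The winding numbers on the two sides differ by one, so the loop surrounds a component of $\{g<a_k\}$. This contradicts Corollary 4.2(a).

**STEP 3: a low component gives a linear blow-up.**

By a diagonal argument, there are radii $\rho_k\to0$ with $|s_k-z_0|+r_k=o(\rho_k)$ and the following property. One of the two components formed in $B_{\rho_k}(z_0)$, say $U_k$, satisfies $\sup_{U_k}(g-a_k)=o(\rho_k)$. For the radii $R=2^jr_k\le\rho_k/2$ with $j\ge0$, set
$$\theta_k(R)=R^{-1}\sup_{U_k\cap B_R(s_k)}(g-a_k).$$
This is at least $c^3$ at the smallest radius, by (4.1), and $o(1)$ at the largest. Let $2R_k$ be a radius where it is minimal. For large $k$ we have $R_k\ge r_k$ and $\theta_k(R_k)\ge\theta_k(2R_k)$. Moreover, $\theta_k(2R_k)\to0$.

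Subtract $a_k$ and rescale $B_{2R_k}(s_k)$ to $B_2$, keeping the letters $g,\psi,U$. Then
$$\mu:=\sup_{U\cap B_2}g\to0,\qquad\sup_{U\cap B_1}g\ge\mu/2 .$$
Fix a smooth $\chi\ge0$ that vanishes on $B_1$ and equals $1$ outside $B_{3/2}$. For $s\ge0$ put
$$E_s=U\cap B_2\cap\{g>\mu\chi+s\},\qquad\phi_s=(g-\mu\chi-s)1_{E_s},\qquad Y(s)=\int\phi_s .$$
We have $E_s\subset B_{3/2}$ and $|Q(\psi+\mu\chi)|\le C\mu$. The Sobolev inequality and Lemma 4.1 give
$$Y^2\le C|E_s|^2\int|\nabla\phi_s|^2\le C\mu|E_s|^2\,Y .$$
Since $Y'=-|E_s|$, it follows that $(\sqrt Y)'\le-1/(2\sqrt{C\mu})$ while $Y>0$. This range includes $0<s<\mu/2$. Therefore
$$\mu/2\le2\sqrt{C\mu Y(0)}\le2C\mu|E_0| .$$

So the measure of $U\cap B_2$ is bounded below, uniformly in $k$. On this set $0<g\le\mu\to0$. Hence the blow-up with centres $s_k$ and radii $R_k$ equals $p\cdot z$ on a set of positive measure. By Lemma 4.4 it is linear, contradicting $(*)$. ∎

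### 4.3. Proof of Theorem 2.2

We first show that the gradient stays away from the open sides of $N$. By symmetry it suffices to consider slopes $(0,q)$ with $0<q<1$. Recall that $h$ is non-decreasing in $x$. If the origin is not pinned, there is a segment $[-a_-,a_+]\times\{0\}\subset D$ with

$$h(-a_-,0)<h(0,0)<h(a_+,0). \tag{4.2}$$

**Lemma 4.5.** *At a point that is not pinned, $h$ cannot be touched from above or below by a $C^2$ function whose gradient there lies in an open side of $N$.*

*Proof.* By symmetry, suppose that $h(0)=0$ and $h\le qy+C|z|^2$ near $0$, with $C>0$. On $R=[-a_-,\tau]\times[-b,b]$ consider
$$\psi=qy+2Cy^2+\varepsilon(1-e^{-Kx}).$$
We have $\sigma_{jj}=\cot\pi p_j-\cot\pi(p_1+p_2)$. So $\sigma_{11}\ge1/(4p_1)$ and $\sigma_{22}\le1$ near $(0,q)$. Choose $b$ small, then $K$ large, then $\varepsilon$ small. Then $\nabla\psi\in N^\circ$ and
$$Q\psi\le-K/4+4C+\sup_R|w|<0 .$$

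Finally choose $\tau$ so small that $C\tau^2<\varepsilon(1-e^{-K\tau})$. Monotonicity in $x$ gives $h\le qy+Cy^2+C\tau^2$ on $R$. Hence $h<\psi$ on the right, top and bottom edges. The same holds on the left edge by (4.2). Since $h(0)=\psi(0)$, the function $h-\psi$ has an interior maximum. This contradicts Corollary 4.2(b). ∎

**Lemma 4.6.** *If $z_0$ is not pinned and $z_k\in\mathcal L$ tend to $z_0$, then $\nabla h(z_k)$ does not converge to a point in an open side of $N$.*

*Proof.* Suppose $\nabla h(z_k)\to(0,q)$. Then $\lambda=f(z_k)$ tends to $0$, and $\arg\lambda\to\pi(1-q)$. Move $z_k$ to the origin and normalize $h(0)=0$. By (4.2), there is a fixed rectangle $R=[-a_-,a_+]\times[-b,b]$ such that, for large $k$, we have $h\le-2b$ on its left edge and $h\ge2b$ on its right edge.

Lemma A.1 provides a classical solution $v$ in the interior of $R$, continuous on $R$, with
$$v(0)=0,\qquad\nabla v(0)=\nabla h(0),\qquad|v|<2b,$$
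which is constant on the top edge and on the bottom edge. Put $g=h-v$. It is negative on the left edge, positive on the right edge, and non-decreasing along the other two. So $\{g>0\}\cap\partial R$ and $\{g<0\}\cap\partial R$ are connected. By Corollary 4.2(a), the sets $\{g>0\}$ and $\{g<0\}$ are connected in $R$.

Near $0$, the function $g$ solves a linear elliptic equation with smooth coefficients, and both $g$ and $\nabla g$ vanish at $0$. By the Hartman–Wintner theorem [HW], there are two possibilities. Either $g$ vanishes near $0$, or its leading Taylor term is, in suitable linear coordinates, a harmonic polynomial of degree at least two.

In the second case, $g$ has alternating signs on four segments issuing from $0$. A path joining the positive segments within $\{g>0\}$ then separates the negative ones, which is impossible.

In the first case, consider the open set where $g$ vanishes locally. Its limit points inside $R$ are liquid by Theorem 2.1(b), and so they belong to it by unique continuation. Hence $g\equiv0$, which is again impossible. ∎

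*Proof of Theorem 2.2.* Let $z_0\notin\mathcal L$ be not pinned, and fix $\varepsilon\in(0,\frac14)$. By Theorem 2.1(b) and Lemma 4.6, there is a disc $B$ about $z_0$, free of pinned points, such that $\nabla h$ is within $\varepsilon$ of a vertex of $N$ on $\mathcal L\cap B$. A $C^2$ function touching $h$ at a point of $B$ has its gradient there in $N$. By Corollary 4.2(b) and Lemma 4.5, that gradient is within $\varepsilon$ of a vertex.

Let $q$ be the difference quotient of $h$ over a horizontal segment in $B$. On this segment $h-qx$ has an interior extremum, say a maximum at $(x_1,y_1)$. As $K\to\infty$, the function
$$h-qx-(x-x_1)^2-K(y-y_1)^2$$
has local maxima tending to $(x_1,y_1)$. The touching functions have $x$-derivative $q+o(1)$ at these points. So $q$ is within $\varepsilon$ of $0$ or $1$.

The space of horizontal segments in $B$ is connected, so all these quotients are near the same value. The same holds for vertical segments. Thus the essential oscillation of $\nabla h$ on $B_r(z_0)$ tends to zero with $r$. This is also true at liquid points, and the theorem follows. ∎

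## 5. Complex structure and the frozen boundary

This section uses only two facts. The function $f$ solves (2.2) on $\mathcal L$, and its graph $\mathcal S$ is closed in $D\times\mathbb H$. The second is Theorem 2.1(b).

### 5.1. Preliminaries

We need the following regularity theorem.

**Theorem C** (Taubes [Ta, Section 6]; Rivière and Tian [RT]). *Let $J$ be a smooth almost complex structure on a ball in $\mathbb R^4$. Consider an integer rectifiable $2$-current of locally finite mass and without boundary, whose tangent planes are positively oriented $J$-complex lines. Its support is the image of a proper $J$-holomorphic map from a possibly disconnected Riemann surface. This map is an embedding outside a discrete set.*

We also use two forms of unique continuation [MW]. A non-constant $J$-holomorphic map has a non-constant Taylor series. Two embedded $J$-holomorphic discs with contact of infinite order coincide near the point of contact.

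Let $\Lambda$ be the set of limit points of $\mathcal S$ in $D\times(\mathbb R\cup\{\infty\})$. It is closed there, and it projects onto $\partial\mathcal L\cap D$. Lift each characteristic to this space by recording its slope $\zeta$, and call the lifts *orbits*. For finite $\zeta$ they are the integral curves of
$$V=\partial_x+\zeta\partial_y+G\,\partial_\zeta,\qquad G=\pi w\,\zeta(1-\zeta).$$

Fix a compact arc $\gamma$ of an orbit **whose endpoints are not in $\Lambda$**. By symmetry, assume $\zeta\in[0,1]$ on $\gamma$. Choose a base point $(x_0,y_0,\zeta_0)\in\gamma$. Given a real point near $\gamma$, follow its orbit to $x=x_0$, and let $I=(I_1,I_2)$ be the values of $\zeta-\zeta_0$ and $y-y_0$ there. Then $VI=0$ and $\det(I_y,I_\zeta)\ne0$.

Now let $\zeta$ be complex, with $\eta=\operatorname{Im}\zeta$, and read $\partial_\zeta$ as a Wirtinger derivative. We call a function *flat* if it vanishes to infinite order at $\eta=0$. By Borel's lemma, $I$ has a smooth extension such that $I(z,\bar\zeta)=\overline{I(z,\zeta)}$ and $I_{\bar\zeta}$ is flat. Then $VI$ is flat too. If $w$ is analytic we use the holomorphic extension, and both expressions vanish.

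The vector $\operatorname{Im}I/\eta$ is smooth, and it equals $I_\zeta\ne0$ at $\eta=0$. Let $\varphi$ be a continuous choice of its argument. We can then write

$$I=a+ir(\cos\varphi,\sin\varphi), \tag{5.1}$$

where $a\in\mathbb R^2$ and $r/\eta$ is smooth and positive.

Differentiating $VI=0$ at real points gives $VI_\zeta=-I_y-G_\zeta I_\zeta$. Therefore $V\varphi\ne0$ on $\gamma$. It follows that $(a,\varphi,r)$ are coordinates near $\gamma$ in $D\times\mathbb C$, in which
$$\gamma=\{a=0,\ r=0,\ \varphi_-\le\varphi\le\varphi_+\}.$$
Two points of $\gamma$ are conjugate exactly when their vectors $I_\zeta$ are parallel. So $\gamma$ has no conjugate points exactly when $\varphi_+-\varphi_-<\pi$.

For small $\delta$, let
$$T=\{|a|^2+r^2<\delta^2,\ \varphi_-\le\varphi\le\varphi_+\},\qquad S=\mathcal S\cap T,$$
and let $\mathbb B\subset\mathbb C^2$ be the ball of radius $\delta$. By the assumption on the endpoints, $\overline{\mathcal S}$ stays away from the two ends of $T$. Thus $S$ is a surface without boundary. Since $\mathcal S$ is closed in $D\times\mathbb H$,

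$$I:S\to\mathbb B\setminus\mathbb R^2\quad\text{is a proper immersion.} \tag{5.2}$$

On $\{\eta\ne0\}$, define an almost complex structure by declaring $V$ and $\partial_{\bar\zeta}$ to be of type $(0,1)$. The fibres $\{z=\text{const}\}$ are complex curves, and $\zeta\mapsto\bar\zeta$ is antiholomorphic. By (2.2), the lift of $\partial_x+f\partial_y$ to $\mathcal S$ is $V$ plus a multiple of $\partial_{\bar\zeta}$. So $\mathcal S$ is a complex curve as well.

### 5.2. Reflection of the liquid region

In this subsection we assume that **$w$ is analytic or $\gamma$ has no conjugate points**. We shrink $\delta$ as needed, and write $\iota$ for conjugation in $\mathbb C^2$.

**Lemma 5.1.** *There is a smooth almost complex structure $J$ on $\mathbb B$ such that $J-i$ vanishes to infinite order on $\mathbb R^2$, the map $\iota$ is antiholomorphic, and $I$ is holomorphic at all points with $r\neq0$ in a neighbourhood of $\overline{\mathcal S}\cap T$. For analytic $w$ one can take $J=i$.*

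*Proof.* The analytic case is clear. In the other case, $I$ is injective on $T\cap\{r\ne0\}$ by (5.1). Up to flat terms, $\overline VI=-2i\eta I_y-GI_\zeta$. So $\det(\overline VI,I_\zeta)$ is $\eta$ times a non-vanishing smooth function. The images of $V$ and $\partial_{\bar\zeta}$ therefore span the same plane as two vectors
$$\partial_{\bar I_j}+\sum_k\mu_{jk}\,\partial_{I_k},\qquad j=1,2,$$
with $\mu_{jk}$ smooth and flat on $T$.

Multiply $\mu$ by a function of $\varphi$ that vanishes near $\varphi_\pm$ and equals $1$ near $\overline{\mathcal S}$. Transfer the product to $\mathbb B$ and extend it by zero. Derivatives of polar coordinates grow only like powers of $1/r$, so the result is smooth and vanishes to infinite order on $\mathbb R^2$. It defines $J$. Each step respects conjugation. ∎

**Lemma 5.2.** *The part of $S$ that is mapped into $\frac14\mathbb B$ has finite area in $\mathbb C^2$, counted with multiplicity.*

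*Proof.* Use a local holomorphic coordinate on $S$, and put $b=\operatorname{Im}I$, so that $r=|b|$. The Cauchy–Riemann equation for $J$ gives
$$|\Delta I|\le Cr|\nabla I|^2,\qquad|\nabla b|^2\ge\tfrac13|\nabla I|^2 .$$
By convexity of the norm, $\Delta r\ge-|\Delta b|$. Hence $\Delta(r+r^2)\ge\frac12|\nabla I|^2$ for small $\delta$.

Choose a smooth $\theta\ge0$ on $\mathbb B$ with small $C^2$ norm, vanishing exactly on $\frac14\overline{\mathbb B}$. Then $\varrho=r+r^2-\theta$ satisfies $\Delta\varrho\ge\frac14|\nabla I|^2$ on $S$. Let $\chi\ge0$ be smooth, compactly supported in $\mathbb B$ and equal to $1$ on $\frac12\mathbb B$. By (5.2), $\chi\,(\varrho-\varepsilon)_+$ has compact support in $S$. Since $(\varrho-\varepsilon)_+$ is subharmonic,
$$\frac14\int_{\{\varrho>\varepsilon\}}\chi|\nabla I|^2\le\int_S\chi\,\Delta(\varrho-\varepsilon)_+=\int_S(\varrho-\varepsilon)_+\,\Delta\chi .$$
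The set $\{\varrho\ge0\}\cap\operatorname{supp}\nabla\chi$ is compact in $\mathbb B\setminus\mathbb R^2$. So, again by (5.2), the right-hand side stays bounded as $\varepsilon\to0$. ∎

**Lemma 5.3.** *The current $\mathcal C=I_\#[S]-\iota_\#I_\#[S]$ has no boundary in $\frac14\mathbb B$.*

*Proof.* Let $\alpha$ be a test $1$-form, and write $\alpha-\iota^*\alpha=\sum_j(A_j\,da_j+B_j\,db_j)$. The $A_j$ vanish on $\mathbb R^2$. Subtracting $d(\sum_j B_jb_j)$ gives a compactly supported form $\beta=O(r)$ with $\mathcal C(d\alpha)=\int_Sd\beta$.

Let $\chi_\varepsilon(r)$ vanish for $r<\varepsilon$ and equal $1$ for $r>2\varepsilon$, with derivative $O(1/\varepsilon)$. By (5.2) and Stokes' theorem,
$$\Big|\int_S\chi_\varepsilon\,d\beta\Big|=\Big|\int_Sd\chi_\varepsilon\wedge\beta\Big|\le C\operatorname{area}\big(S\cap\{r<2\varepsilon,\ |I|<\delta/4\}\big).$$
This tends to zero by Lemma 5.2. ∎

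**Proposition 5.4.** *Near $\gamma$, the graph $\mathcal S$ is a finite disjoint union of sheets. Each sheet is parametrized by $\xi$ in a small punctured disc or upper half-disc, so that $I=\Gamma(\xi)$. Here $\Gamma$ is a non-constant $J$-holomorphic map of the full disc, with $\Gamma(0)=0$. For a half-disc, $\Gamma(\bar\xi)=\overline{\Gamma(\xi)}$.*

*Proof.* Since $\iota$ is antiholomorphic, both parts of $\mathcal C$ are positively oriented, and they do not cancel. By Lemmas 5.2 and 5.3, Theorem C applies. Let $F$ be the resulting parametrization of the support.

The map $\iota$ lifts to an antiholomorphic involution of the domain of $F$. Take small coordinate discs about the finitely many points of $F^{-1}(0)$. If such a point is fixed, choose the coordinate so that the involution is $\xi\mapsto\bar\xi$. Away from the centres, $F$ is injective on these discs, so it takes real values exactly at fixed points.

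Near $0$, the non-real part of the support is therefore a finite disjoint union of embedded punctured discs and half-discs. By (5.2), the part of $S$ above each of them is a finite covering, possibly empty. A covering of a half-disc is trivial. A connected finite covering of a punctured disc has the form $\xi\mapsto\xi^k$. ∎

**Corollary 5.5.** *If $\gamma$ has no conjugate points, then every sheet is a half-disc with $\Gamma'(0)\ne0$. Its parametrization extends to a smooth map from the full disc to $D\times\mathbb C$ that commutes with conjugation. In particular, $\Lambda\cap\gamma$ is finite.*

*Proof.* Since $\varphi_+-\varphi_-<\pi$, some real linear form $L$ satisfies $|\operatorname{Im}I|\le\operatorname{Im}L(I)$ on $S$. Since $J-i$ vanishes to infinite order at $0$, the Taylor series of $\Gamma$ involves only $\xi$. Let $v\xi^k$ be its leading term. Then
$$|\operatorname{Im}(v\xi^k)|\le\operatorname{Im}(L(v)\xi^k)$$
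for all $\xi$ in the sheet. This forces $L(v)\ne0$. The right-hand side cannot change sign, so the sheet is a half-disc and $k=1$.

Now $E=\operatorname{Im}\Gamma/\operatorname{Im}\xi$ is smooth, and $E(0)=\Gamma'(0)\ne0$. By (5.1), the sheet is given by
$$a=\operatorname{Re}\Gamma,\qquad\varphi=\arg E,\qquad r=|E|\operatorname{Im}\xi .$$
These formulas give the extension, which meets $\gamma$ only at $\xi=0$. ∎

### 5.3. Proof of Theorem 2.3

For $m\in\Lambda$, let $\gamma(m)$ be the largest connected subset of the orbit of $m$ that contains $m$ and lies in $\Lambda$. If $\gamma(m)$ is not compact, its projection contains a ray. If it is compact, it lies in slightly larger arcs $\gamma$ whose endpoints are outside $\Lambda$. When $\gamma(m)$ has no conjugate points, such a $\gamma$ can be chosen without them, and Corollary 5.5 gives $\gamma(m)=\{m\}$.

So if $z_0\in\partial\mathcal L\cap D$ lies on no ray and no bridge, Corollary 5.5 applies at every $m\in\Lambda$ above $z_0$. These $m$ form a compact set. Near $z_0$, the region $\mathcal L$ is therefore the union of the projections of finitely many sheets. We now compute these projections.

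**STEP 1: expansion of a sheet.**

Consider a sheet centred at $m=(z_0,\zeta_0)$. Use $m$ as the base point for $I$, and take $x_0=0$. Then $I_\zeta(m)=(1,0)$, so we may normalize $\Gamma'(0)=(1,0)$.

The image of the fibre $\{z=z_0\}$ is a $J$-holomorphic disc with Taylor series $(\zeta-\zeta_0,0)$. The sheet is part of a graph, so it does not lie in this fibre. By unique continuation,
$$\Gamma(\xi)=\big(\xi+O(\xi^2),\ \kappa\xi^n+O(\xi^{n+1})\big)$$
for some $n\ge2$ and real $\kappa\ne0$.

Let $s$ be the vertical displacement from the characteristic defined by $m$, and use $(x,s)$ as coordinates. At real points, the definition of $I$ gives
$$s=I_2+xI_1+x^2R(x,I),\qquad R(x,0)=0 .$$
As an identity of Taylor series with real coefficients, this holds for complex $\zeta$ too. On the sheet, $x$ and $s$ are real smooth functions of $\xi$ that vanish at $0$. Substitute $I=\Gamma(\xi)$. Taking the imaginary part divided by $\operatorname{Im}\xi$, and then the real part, we find

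$$x=-\kappa\,\frac{\operatorname{Im}\xi^n}{\operatorname{Im}\xi}+O(|\xi|^n),\qquad s=\kappa\operatorname{Re}\xi^n+x\operatorname{Re}\xi+O(|\xi|^{n+1}). \tag{5.3}$$

**STEP 2: $n\le3$.**

By (5.3), $x$ vanishes along curves tangent to the rays $\arg\xi=j\pi/n$, for $0<j<n$. On them $s=(-1)^j\kappa|\xi|^n(1+o(1))$. If $n\ge4$, the curves with $j=1$ and $j=3$ cover the same initial segment of a half-axis. This is impossible, because $\mathcal S$ is a graph.

**STEP 3: folds and cusps.**

Write $\xi=\alpha+i\beta$. The functions $x$ and $s$ are even in $\beta$. By Whitney's theorem on even functions, they are smooth in $\alpha$ and $\tau=\beta^2$. For $n=2$,
$$x=-2\kappa\alpha+O(|\xi|^2),\qquad s=-\kappa(\alpha^2+\tau)+O(|\xi|^3).$$
So $(\alpha,\tau)\mapsto(x,s)$ is a local diffeomorphism. It maps $\{\tau>0\}$ to one side of an arc $s=-x^2/(4\kappa)+O(x^3)$, namely the side that does not contain the characteristic $s=0$. This is a fold.

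For $n=3$,
$$x=-\kappa(3\alpha^2-\beta^2)+O(|\xi|^3),\qquad s=-2\kappa\alpha|\xi|^2+O(|\xi|^4).$$
The real diameter is mapped to a cusp curve in $\partial\mathcal L$. If $s=0$ and $\xi\ne0$, then $\alpha=O(|\xi|^2)$, and so $x/\kappa>0$. In particular, only $\xi=0$ is mapped to $z_0$. Near $z_0$, the boundary of the projection is therefore the cusp curve. The projection misses the half-axis $\{s=0,\ x/\kappa<0\}$, so it is exactly the wide side.

**STEP 4: several sheets.**

By Step 3, the points of $\Lambda$ above $z_0$ are isolated, and hence finite in number. Distinct sheets centred at these points have disjoint projections. At $z_0$, a fold occupies an angle $\pi$ and a cusp occupies an angle $2\pi$. So there is either one sheet, or there are two folds with a common tangent. In the second case they have the same tangent characteristic, and $z_0$ is a tacnode. This proves the first assertion.

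**STEP 5: analytic $w$.**

If $z_0$ lies on no ray, Proposition 5.4 applies around $\gamma(m)$ for each $m\in\Lambda$ above $z_0$, with $\Gamma$ holomorphic. Near $\gamma$, the set $\Lambda$ consists of limit points of the sheets, which are of two kinds.

Those with $\xi\to0$ form, for each sheet, a compact connected subset of $\gamma$. The others come from real $\xi\ne0$ on the edge of a half-disc. By (5.1) they are given by
$$a=\Gamma(\xi),\qquad\varphi=\arg\Gamma'(\xi),\qquad r=0 .$$
Since $\Gamma'(\xi)$ is a power of $\xi$ times a non-vanishing analytic vector, the two arcs $\pm\xi>0$ extend analytically to $\xi=0$.

So $\Lambda$ is a finite union of analytic arcs near $\gamma$. Finitely many such neighbourhoods cover the part of $\Lambda$ above $z_0$, and projecting to $D$ finishes the proof. ∎

### 5.4. Proof of Theorem 2.4

On a sheet with $n=2$, the functions $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta/\beta$ are smooth and even in $\beta$, and the second is positive. They are therefore smooth functions of $(\alpha,\tau)$, and hence of $z$. Since $\tau/d$ is smooth and positive, we get $f=A+i\sqrt d\,B$.

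The slope of the tangent at $z_0$ is $A(z_0)=\zeta_0$. If it is not a lattice direction, we may assume $0<\zeta_0<1$. Then (2.1) gives $\nabla h=(0,1)+\sqrt d\,H$, with $H$ smooth and non-zero. So $h-y$ is constant on the arc. Integrating along normals gives $h=\ell+d^{3/2}\Phi$ with $\Phi$ smooth. On the arc we have $H=\frac32\Phi\nabla d$, so $\Phi\ne0$. If $w$ is analytic, every map in the argument is analytic. ∎

## 6. Lozenge tilings of polygons: proof of Theorem 2.5

We first extend the minimizer across $\partial P$, in the spirit of the frozen extensions of [ADPZ].

**Lemma 6.1.** *For every $z_0\in\partial P$, the function $h$ extends to a minimizer in a disc about $z_0$.*

*Proof.* Take $z_0=0$ and $h(0)=0$. The three lattice lines through $0$ cut the plane into six sectors, each spanned by some $\nu_i$ and $-\nu_j$. Let $g$ be linear on each sector, with $g(t\nu_j)=c_jt$ for all $j$ and all real $t$. Its gradients are vertices of $N$, so it is admissible.

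For a small disc $B$ about $0$, the set $\Sigma=\overline B\setminus P$ is a union of consecutive sectors. Since the boundary values are natural, $h=g$ on the two edges of $\Sigma$. Extend $h$ to $\Sigma$ by a minimizer of (1.1) with boundary values $g$.

Let $v$ be admissible on $\overline B$ and equal to the extension on $\partial B$. The set $\Sigma$ contains a radius in some direction $\nu_i$, and $v=g$ at its outer end. The gradient constraint along this radius gives $v(0)\ge0$. A radius in some direction $-\nu_j$ gives $v(0)\le0$ in the same way.

Thus $v=g$ at both ends of each edge of $\Sigma$. Since $g$ is saturated on the edges, $v=g$ along them. We can now compare energies on $B\cap P$ and on $\Sigma$ separately, and the extension is minimal on both. ∎

The point $z_0$ is not liquid for the extension, because it is the end of a saturated segment. By Theorem 2.1(b), $\nabla h\to\partial N$ as we approach $z_0$ within $\mathcal L$. Hence the graph of $f$ over $\mathcal L\subset P$ is closed in $D\times\mathbb H$, where $D$ is now a neighbourhood of $\overline P$. Section 5 applies with this $D$. Since $\partial\mathcal L$ is compact in $D$, there are no rays.

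Suppose that $w$ is analytic. The compact set $\Lambda$ is covered by finitely many of the neighbourhoods in Step 5 of Section 5.3. So $\partial\mathcal L$ is a finite union of analytic arcs. Such a set is subanalytic of dimension at most one. It is therefore a finite graph with finitely many singular points, and there are only finitely many cusps and tacnodes.

In each of these neighbourhoods, every orbit other than that of $\gamma$ meets $\Lambda$ in a finite set. Hence only finitely many of the arcs $\gamma(m)$ are not points. They project to bridges, and Steps 1–4 apply at all other points of $\partial\mathcal L$. This proves (a).

Under the assumption of (b) there are no bridges, so every point of $\partial\mathcal L$ is a fold, a cusp or a tacnode. By these local forms, cusps and tacnodes cannot accumulate. By compactness they are finite in number, and $\partial\mathcal L$ is again a finite graph.

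In both cases $\mathcal L$ is a union of faces of a finite plane graph, which gives the last assertion. ∎

## Appendix A. Comparison solutions

**Lemma A.1.** *Let $R=[-a_-,a_+]\times[-b,b]$, let $w$ be smooth near $R$, and fix $\varepsilon>0$. For all sufficiently small $\lambda\ne0$ with $\varepsilon\le\arg\lambda\le\pi-\varepsilon$, there is a classical solution $v$ in the interior of $R$ with $v(0)=0$ and complex slope $\lambda$ at the origin. It extends continuously to $R$, satisfies $|v|<2b$, and is constant on each horizontal edge. The bound on $|\lambda|$ is uniform under small translations of $w$.*

*Proof.* We may assume $w\in C_c^\infty(\mathbb R^2)$. Put $\beta(y)=1-y^2/b^2$ and $W=\int_0^xw\,dx$. We look for a solution of (2.2) of the form
$$\tilde f=\lambda\,\beta(y)\,e^{\pi W+\phi},\qquad\phi(0)=0 .$$
Introduce the variables
$$X=\int_0^xe^{\pi W}dx,\qquad Y=\frac1{|\lambda|}\int_0^y\frac{dy}{\beta}.$$
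The interior of $R$ is mapped into a fixed strip $|X|\le X_0$. With $\omega=\lambda/|\lambda|$, equation (2.2) becomes

$$\phi_X+\omega\phi_Y=\omega(1-e^\phi)\phi_Y-\lambda e^\phi\big(\beta'+\pi\beta(w+W_y)+\beta X_y\,\phi_X\big). \tag{A.1}$$

On the strip, the coefficients and their first derivatives in $X$ and $Y$ are bounded uniformly in $\lambda$.

The operator $\partial_X+\omega\partial_Y$ has a right inverse from $C^{0,1/2}$ to $C^{1,1/2}$ on the strip, bounded uniformly in $\omega$. To construct it, first extend the right-hand side to a function supported in $|X|\le2X_0$. Then convolve with the fundamental solution $c\,e^{-Z^2}/Z$, where $Z=Y-\omega X$. This kernel has the Cauchy singularity, and it decays rapidly in $Y$ for bounded $X$. Finally, subtract the value at the origin.

The right-hand side of (A.1) is $O(|\lambda|)$ at $\phi=0$. On a ball of radius $C|\lambda|$ in $C^{1,1/2}$, its Lipschitz constant is $O(|\lambda|)$. The contraction principle gives a solution $\phi=O(|\lambda|)$ with $\phi(0)=0$, and it is smooth by elliptic regularity.

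Since $\arg\tilde f=\arg\lambda+O(|\lambda|)$, we have $\tilde f\in\mathbb H$. By (2.1), $\tilde f$ is the complex slope of a classical solution $v$ with $v(0)=0$. It satisfies
$$0<v_y<1,\qquad v_x=-\tfrac1\pi\arg(1-\tilde f)=O(|\lambda|\beta).$$
Hence $|v|\le b+O(|\lambda|)$, and $v$ is constant on the edges $y=\pm b$. ∎

## References

[ADPZ] K. Astala, E. Duse, I. Prause and X. Zhong, *Dimer models and conformal structures*, Comm. Pure Appl. Math. (2026).

[AH] A. Aggarwal and J. Huang, *Edge statistics for lozenge tilings of polygons, II: Airy line ensemble*, arXiv:2108.12874.

[Al] H. Alexander, *Continuing 1-dimensional subvarieties*, Math. Ann. 191 (1971).

[BGR] A. Borodin, V. Gorin and E. Rains, *$q$-distributions on boxed plane partitions*, Selecta Math. 16 (2010).

[Ch] E. M. Chirka, *Regularity of the boundaries of analytic sets*, Mat. Sb. 117 (1982).

[CKP] H. Cohn, R. Kenyon and J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).

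[DDL] M. Duits, E. Duse and W. Liu, *Lozenge tilings of a hexagon and $q$-Racah ensembles*, arXiv:2311.13407.

[DK] E. Dimitrov and A. Knizel, *Log-gases on quadratic lattices via discrete loop equations and $q$-boxed plane partitions*, J. Funct. Anal. 276 (2019).

[DS] D. De Silva and O. Savin, *Minimizers of convex functionals arising in random surfaces*, Duke Math. J. 151 (2010).

[FO] R. Finn and R. Osserman, *On the Gauss curvature of non-parametric minimal surfaces*, J. Analyse Math. 12 (1964).

[GH] V. Gorin and J. Huang, *Dynamical loop equation*, Ann. Probab. 52 (2024).

[Hu] J. Huang, *Height fluctuation for lozenge tilings of polygons*, arXiv:2609.04789.

[HW] P. Hartman and A. Wintner, *On the local behavior of solutions of non-parabolic partial differential equations*, Amer. J. Math. 75 (1953).

[KO] R. Kenyon and A. Okounkov, *Limit shapes and the complex Burgers equation*, Acta Math. 199 (2007).

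[LM] C. LeBrun and L. J. Mason, *Zoll manifolds and complex surfaces*, J. Differential Geom. 61 (2002).

[MPT] A. Morales, I. Pak and M. Tassy, *Asymptotics for the number of standard tableaux of skew shape and for weighted lozenge tilings*, Combin. Probab. Comput. 31 (2022).

[Mu] S. Munoz, *Optimal regularity at the free boundary in one-dimensional first-order mean field games*, arXiv:2605.06871.

[MW] M. Micallef and B. White, *The structure of branch points in minimal surfaces and in pseudoholomorphic curves*, Ann. of Math. 141 (1995).

[RT] T. Rivière and G. Tian, *The singular set of 1-1 integral currents*, Ann. of Math. 169 (2009).

[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[Si] N. Sibony, *Quelques problèmes de prolongement de courants en analyse complexe*, Duke Math. J. 52 (1985).

[Ta] C. H. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).
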